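\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Classification of multi-solitons]{Unconditional classification of multi-solitons for Klein-Gordon equations in all dimensions}
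\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the pure multi-solitons of the nonlinear Klein-Gordon equation in every dimension and for every energy-subcritical power. We assume no rate of convergence, and we allow internal modes and threshold resonances. Any solution which converges in the energy space to a given sum of travelling ground states, or of non-degenerate excited states, with distinct velocities converges exponentially. These solutions form a Lipschitz manifold whose dimension is the total Morse index. This proves a conjecture of Friederich, and extends a theorem obtained by Chen and Jendrej for the cubic equation in three dimensions. The same argument gives unconditional uniqueness of multi-kinks in dimension $1+1$. The proof combines the dilation identity with the law of motion of the centre of energy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
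\tableofcontents

\section{Introduction}
We study real-valued solutions of
\begin{equation}\label{eq:nkg}
\partial_t^2\psi-\Delta\psi+\psi-f(\psi)=0,\qquad (t,x)\in\R^{1+d},\quad d\ge1,
\end{equation}
the model case being an energy-subcritical power $f(\psi)=|\psi|^{p-1}\psi$. A \emph{bound state} is a non-zero solution $Q\in H^1(\R^d)$ of $-\Delta Q+Q-f(Q)=0$. For $\beta\in\R^d$ with $|\beta|<1$, put
\[
\gamma:=(1-|\beta|^2)^{-1/2},\qquad \Lambda_\beta x:=x+(\gamma-1)|\beta|^{-2}(\beta\cdot x)\beta,\qquad \Lambda_0x:=x.
\]
By Lorentz invariance, $Q(\Lambda_\beta(x-\beta t-x_0))$ solves \eqref{eq:nkg}. Given finitely many such travelling waves with distinct velocities, there is a solution which converges to their sum as $t\to\infty$. This is due to C\^ote-Mu\~noz \cite{CMu} for ground states and to C\^ote-Martel \cite{CMa} for general bound states. Such solutions are called pure multi-solitons. In this paper we find all of them.

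\subsection{Related literature}
For generalized KdV equations, pure multi-solitons were classified without any assumption on the rate of convergence by Martel \cite{Mart} and Combet \cite{Com}. Their proofs rest on monotonicity properties specific to those equations. For the Schr\"odinger equation, C\^ote-Friederich \cite{CF} obtained uniqueness under an algebraic rate.

For \eqref{eq:nkg}, Friederich \cite{Fri} classified the solutions which converge to a sum of ground states at a rate $t^{-\alpha}$ with $\alpha>3$, for nonlinearities of class $C^2$ (which forces $d\le5$). He conjectured that no rate is needed. Chen-Jendrej \cite[Theorems 1.8 and 1.9]{CJ} proved this for $d=p=3$, together with conditional asymptotic stability. They rely on Strichartz estimates with moving potentials \cite{CJ2}, which require the linearized operator to have no gap eigenvalue and no threshold resonance. This condition fails, for example, when $d=1$ and $1<p\le3$. To our knowledge, \cite{CJ} contains the only unconditional classification for \eqref{eq:nkg} with several solitons.

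For scalar fields in dimension $1+1$, Chen-Jendrej \cite{CJ3} proved uniqueness of exponentially convergent multi-kinks, and left unconditional uniqueness as an open problem. Recently, Martel-Merle \cite{MM2} classified multi-solitons with collinear velocities for the energy-critical wave equation in dimension five, assuming a rate $t^{-1/2-\delta}$.

\subsection{Basic settings and main results}
We assume throughout that, for some $\theta>0$ and some $p>1$ with $(d-2)p<d+2$,
\begin{equation}\label{eq:H}
f\in C^{1,\theta}_{\rm loc}(\R),\qquad f(0)=f'(0)=0,\qquad |f'(s)|\lesssim 1+|s|^{p-1}.
\end{equation}
All energy-subcritical powers satisfy \eqref{eq:H}. If $d=1$ the growth condition is no restriction, since the solutions considered below are bounded for large times. We write $W(s):=\frac12s^2-\int_0^sf$, $\cH:=H^1\times L^2$ and $\bs\psi:=(\psi,\partial_t\psi)$.

\begin{defn}
A bound state $Q$ is \emph{non-degenerate} if the kernel of $L_Q:=-\Delta+W''(Q)$ is spanned by the functions $\partial_iQ$ and $x_i\partial_kQ-x_k\partial_iQ$. Its \emph{Morse index} is the number of negative eigenvalues of $L_Q$, counted with multiplicity.
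\end{defn}

For every energy-subcritical power, the ground state and its opposite are non-degenerate and have Morse index one \cite{Wein,Kw,CGNT}.

Fix non-degenerate bound states $Q_1,\dots,Q_N$ with Morse indices $k_1,\dots,k_N$, and distinct velocities $\beta_1,\dots,\beta_N$ with $|\beta_j|<1$. Set $K:=k_1+\dots+k_N$ and, for $\bs y=(y_1,\dots,y_N)\in\R^{dN}$,
\[
\bs Q(\bs y):=\sum_{j=1}^N(q_j,-\beta_j\cdot\nabla q_j),\qquad q_j(x):=Q_j(\Lambda_{\beta_j}(x-y_j)).
\]
In our first result the centres may follow arbitrary paths, as in \cite[Definition 1.7]{CJ}.

\begin{thm}\label{thm:exp}
There exist $L_0,\sigma_0>0$, depending only on $f$, the $Q_j$ and the $\beta_j$, with the following property. Let $\psi$ be a solution of \eqref{eq:nkg} defined for large $t$, and let $\bar y_j(t)$ be continuous paths with $|\bar y_j-\bar y_k|\ge L_0$ for $j\ne k$. Assume that
\[
\lim_{t\to\infty}\|\bs\psi(t)-\bs Q(\bar{\bs y}(t))\|_\cH=0 .
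\]
Then one of the following holds.
\begin{itemize}
\item[(i)] The limit $\bs x_0:=\lim_{t\to\infty}(\bar{\bs y}(t)-\bs\beta t)$ exists, and $\|\bs\psi(t)-\bs Q(\bs\beta t+\bs x_0)\|_\cH\lesssim e^{-\sigma_0t}$.
\item[(ii)] There is $c>0$ such that, for all large $t$,
\[
\|\bs\psi(t)-\bs Q(\bar{\bs y}(t))\|_\cH\ge ct^{-1/2}\qquad\text{and}\qquad|\bar{\bs y}(t)-\bs\beta t|\ge c\log t .
\]
\end{itemize}
\end{thm}

When the asymptotic lines are prescribed, (ii) is impossible, and we obtain a full classification. Let $\cH_0:=\cH$ if $d\le6$ and $\cH_0:=H^{1/2}\times H^{-1/2}$ if $d\ge7$. We identify solutions which coincide for large times.

\begin{thm}\label{thm:class}
Let $\bs x_0\in\R^{dN}$, and let $\mathcal M$ be the set of solutions of \eqref{eq:nkg} such that
\begin{equation}\label{eq:pure}
\lim_{t\to\infty}\|\bs\psi(t)-\bs Q(\bs\beta t+\bs x_0)\|_\cH=0 .
\end{equation}
For every $\psi\in\mathcal M$ the convergence holds at the rate $e^{-\sigma_0t}$, and $\mathcal M$ is a Lipschitz manifold of dimension $K$, homeomorphic to $\R^K$.

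More precisely, there are $\delta_0>0$ and, for all large $T$, maps $b\mapsto\psi_{T,b}$ from $\{b\in\R^K:|b|<\delta_0\}$ to $\mathcal M$ such that $b\mapsto\bs\psi_{T,b}(T)\in\cH_0$ is bi-Lipschitz onto its image. Every element of $\mathcal M$ lies in the range of these maps for all large $T$, and a sequence of them is a Lipschitz atlas of $\mathcal M$.
\end{thm}

For ground states, $K=N$. In the setting of \cite{Fri}, exponential convergence removes the decay assumption from the classification theorem of that paper, which proves the conjecture stated there. For $d=p=3$ we recover \cite[Theorem 1.9]{CJ}, without using the spectral gap condition.

The method also settles the problem raised in \cite{CJ3}. Let now $W\in C^\infty(\R)$ be non-negative, with $W''>0$ at each of its zeros and $\int_0^\infty\sqrt W=\int_{-\infty}^0\sqrt W=\infty$, and consider
\begin{equation}\label{eq:kink}
\partial_t^2\psi-\partial_x^2\psi+W'(\psi)=0,\qquad(t,x)\in\R^{1+1}.
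\end{equation}
The $\phi^4$, $\phi^6$ and sine-Gordon models are examples. Let $w_0,\dots,w_N$ be zeros of $W$ such that $w_{j-1}$ and $w_j$ are adjacent, and let $Q_j$ be a static solution going from $w_{j-1}$ to $w_j$. Let $-1<\beta_1<\dots<\beta_N<1$. Define $\bs Q(\bs y)$ as above, with its first component replaced by $w_0+\sum_j(q_j-w_{j-1})$.

\begin{thm}\label{thm:kink}
For every $\bs x_0\in\R^N$, equation \eqref{eq:kink} has exactly one solution satisfying \eqref{eq:pure}. Moreover, Theorem \ref{thm:exp} holds for \eqref{eq:kink}, for paths with $\bar y_{j+1}-\bar y_j\ge L_0$.
\end{thm}

\begin{rem}
We do not know whether (ii) can occur. For the ground state with $d=p=3$ it is excluded by \cite[Theorem 1.8]{CJ}. In general we exclude it only when one of its two inequalities is known to fail, which is the case under \eqref{eq:pure}. We prove nothing about solutions which carry radiation.
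\end{rem}

\subsection{Outline of the paper}
Section \ref{sec:prelim} contains the conservation laws, coercivity estimates and modulation equations. In Section \ref{sec:exp} we prove Theorem \ref{thm:exp}. If the convergence is not exponential, the squared error is comparable to a localized energy $\cG(t)$. The dilation identity of Morawetz \cite{Mor} shows that $t\cG(t)$ cannot become small, so $\int^t\cG\gtrsim\log t$. On the other hand, $\cG$ is controlled by the time derivative of a localized centre of energy, so $\int^t\cG$ is bounded by the displacement of the solitons from the lines $\beta_jt$.

Localizing the momentum with a weight close to $x/t$ is an idea of Martel-Merle \cite{MM1}. It was used for \eqref{eq:nkg} in \cite{Fri}, and the exponent $1/2$ appears in \cite{MM2}. The new points here are a version of this argument which reaches the endpoint for arbitrary velocities, and the use of the centre of energy to derive the decay instead of assuming it.

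Section \ref{sec:class} proves Theorem \ref{thm:class} by a contraction in exponentially weighted spaces, following the scheme of \cite{CJ3,CJ}. Section \ref{sec:kink} treats kinks.

\subsection{Notations}
Pairs are written $\bs v=(v_1,v_2)$. We set $|\bs v|^2:=v_1^2+|\nabla v_1|^2+v_2^2$ and $\|\bs v\|:=\|\bs v\|_\cH$, and $\la\cdot,\cdot\ra$ is the $L^2$ pairing. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. We decrease $\theta$ so that $\theta\le\min(p-1,1/d)$. Then, for $s$ in a bounded set and all $h\in\R$,
\begin{equation}\label{eq:holder}
|f'(s+h)-f'(s)|\lesssim|h|^\theta+|h|^{p-1},
\end{equation}
and $H^1$ embeds into $L^{2+2\theta}\cap L^{p+1}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Strichartz estimates and conservation laws}
Let $I$ be an interval of length at most $1$. If $d\le6$, we set
\[
\|v\|_{\cS}=\|v\|_{\cS_0}:=\|\bs v\|_{L^\infty\cH}+\|v\|_{L^pL^{2p}},\qquad \cS^*=\cS_0^*:=L^1L^2 .
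\]
If $d\ge7$, we set $r:=\frac{2(d+1)}{d-1}$, $r_*:=\frac{2(d+1)}{d-2}$ and
\begin{align*}
\|v\|_\cS&:=\|\bs v\|_{L^\infty\cH}+\|v\|_{L^rB^{1/2}_{r,2}}+\|v\|_{L^{r_*}_{t,x}},&\cS^*&:=L^1L^2+L^{r'}B^{1/2}_{r',2},\\
\|v\|_{\cS_0}&:=\|\bs v\|_{L^\infty\cH_0}+\|v\|_{L^r_{t,x}},&\cS_0^*&:=L^1L^2+L^{r'}_{t,x}.
\end{align*}
The free Strichartz estimates \cite{GV2,GV3,IMN} state that, for $t_0\in I$ and $g=\partial_t^2v-\Delta v+v$,
\begin{equation}\label{eq:str}
\|v\|_{\cS(I)}\lesssim\|\bs v(t_0)\|_\cH+\|g\|_{\cS^*(I)},\qquad
\|v\|_{\cS_0(I)}\lesssim\|\bs v(t_0)\|_{\cH_0}+\|g\|_{\cS_0^*(I)}.
\end{equation}
Solutions of \eqref{eq:nkg} are understood in the usual class of the local Cauchy theory \cite{GV1,GV2}: they are continuous in $\cH$ and have locally finite $\cS$ norm. Define
\begin{gather*}
e:=\tfrac12(\psi_t^2+|\nabla\psi|^2)+W(\psi),\qquad m:=-\psi_t\nabla\psi,\\
\mathsf T:=\nabla\psi\otimes\nabla\psi+\big(\tfrac12\psi_t^2-\tfrac12|\nabla\psi|^2-W(\psi)\big)\mathrm{Id}.
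\end{gather*}
By a standard mollification, the following hold in the sense of distributions:
\begin{equation}\label{eq:cons}
\partial_te+\Div m=0,\quad\ \partial_tm+\Div\mathsf T=0,\quad\ 
\partial_t(\psi\psi_t)-\Div(\psi\nabla\psi)=\psi_t^2-|\nabla\psi|^2-\psi W'(\psi).
\end{equation}
All the densities are in $L^\infty_{\rm loc}L^1_x$, so these identities may be tested against bounded Lipschitz weights.

For a space-time vector field $X=(X^0,X')$, let
\[
P_X:=(X^0e-X'\cdot m,\ X^0m-\mathsf TX').
\]
This current is divergence free if $X$ is constant. The \emph{dilation current} is
\[
\Pi:=P_{(t,x)}+\tfrac{d-1}2(\psi\psi_t,-\psi\nabla\psi).
\]
Since the divergence of $P_{(t,x)}$ is $e-\operatorname{tr}\mathsf T$, we get from \eqref{eq:cons}
\begin{equation}\label{eq:div}
\partial_\mu\Pi^\mu=(d+1)W(\psi)-\tfrac{d-1}2\psi W'(\psi)=\psi^2+O(|\psi|^{2+\theta}+|\psi|^{p+1}).
\end{equation}
With $\psi_r:=\frac x{|x|}\cdot\nabla\psi$, a direct computation gives the flux through light cones:
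\begin{equation}\label{eq:flux}
\Pi^0-\tfrac{x}{|x|}\cdot\Pi'=\tfrac{t+|x|}2(\psi_t+\psi_r)^2+\tfrac{d-1}2\psi(\psi_t+\psi_r)+(t-|x|)\big(\tfrac12(|\nabla\psi|^2-\psi_r^2)+W(\psi)\big).
\end{equation}

\subsection{Spectral theory}
Bound states are of class $C^2$ and decay exponentially together with their first two derivatives. To account for rotations, choose a space $\mathfrak m_j$ of skew-symmetric matrices such that the $\partial_iQ_j$ and the $(\omega x)\cdot\nabla Q_j$, with $\omega$ in a basis of $\mathfrak m_j$, form a basis of $\ker L_{Q_j}$. For a radial state, $\mathfrak m_j=\{0\}$. From now on, for $y_j\in\R^d$ and small $\omega_j\in\mathfrak m_j$, we write
\[
q_j(x):=Q_j\big(e^{\omega_j}\Lambda_{\beta_j}(x-y_j)\big),\qquad\bs q_j:=(q_j,-\beta_j\cdot\nabla q_j),\qquad\bs q=(q,\dot q):=\sum_j\bs q_j .
\]
Let $M_j:=\int\frac12|\nabla Q_j|^2+W(Q_j)$. The pair $\bs q_j$ is a critical point of $\int(e-\beta_j\cdot m)$, with critical value $M_j/\gamma_j$. For a travelling wave, \eqref{eq:cons} gives $\Div(m-\beta_je)=0$, hence $\int m=\beta_j\int e$. Therefore the energy of $\bs q_j$ is $\gamma_jM_j$.

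The Hessian at $\bs q_j$ is given by
\[
\la H_j\bs v,\bs v\ra=\|v_2+\beta_j\cdot\nabla v_1\|_{L^2}^2+\la\widetilde L_jv_1,v_1\ra,\qquad \widetilde L_j:=-\Delta+(\beta_j\cdot\nabla)^2+W''(q_j).
\]
The operator $\widetilde L_j$ is conjugate to $L_{Q_j}$. The derivatives $\xi_{jl}$ of $q_j$ with respect to $(y_j,\omega_j)$ form a basis of its kernel, and $\cK_j:=\ker H_j$ is spanned by the pairs $(\xi_{jl},-\beta_j\cdot\nabla\xi_{jl})$. In the moving frame the linearized equation is $\partial_t\bs v=JH_j\bs v$, where $J\bs v:=(v_2,-v_1)$.

Let $\phi_{jk}$, $1\le k\le k_j$, be orthonormal eigenfunctions of $L_{Q_j}$ with eigenvalues $-\nu_{jk}^2<0$, and put $\lambda_{jk}:=\nu_{jk}/\gamma_j>0$. Boosting the solutions $e^{\pm\nu_{jk}t}\phi_{jk}$ gives
\begin{gather*}
Y^\pm_{jk}:=e^{\mp\gamma_j\nu_{jk}\beta_j\cdot(x-y_j)}\phi_{jk}\big(e^{\omega_j}\Lambda_{\beta_j}(x-y_j)\big),\qquad
\cY^\pm_{jk}:=\big(Y^\pm_{jk},(\pm\lambda_{jk}-\beta_j\cdot\nabla)Y^\pm_{jk}\big),
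\end{gather*}
with $JH_j\cY_{jk}^\pm=\pm\lambda_{jk}\cY_{jk}^\pm$. These functions and their derivatives of first order decay exponentially, because $\phi_{jk}$ and its first two derivatives are $O(e^{-\nu_{jk}|x|})$. Put $\alpha_{jk}^\pm:=J\cY^\mp_{jk}$, so that $H_j\cY^\mp_{jk}=\pm\lambda_{jk}\alpha^\pm_{jk}$ and $\alpha_{jk}^\pm\perp\cK_j$. For $\bs v\in\cH$ we define
\[
a^\pm_{jk}:=\la\alpha^\pm_{jk},\bs v\ra,\qquad n_{jl}:=\la\xi_{jl},v_1\ra,\qquad\tilde n_{jl}:=\la\xi_{jl},v_2+\beta_j\cdot\nabla v_1\ra .
\]
We denote by $a^\pm$, $a=(a^+,a^-)$, $n$ and $\tilde n$ the vectors of all these components. The next lemma is known \cite{CMu,CMa,CJ1}; we recall the argument.

\begin{lem}\label{lem:one}
We have $\la H_j\bs v,\bs v\ra\ge c\dist(\bs v,\cK_j)^2-C\sum_{k,\pm}(a_{jk}^\pm)^2$. Moreover, the matrix $(\la\alpha^-_{jk},\cY^-_{jl}\ra)_{k,l}$ is invertible.
\end{lem}

\begin{proof}
Let $E^\pm$ be the span of the $\cY^\pm_{jk}$. The sum $E^++E^-+\cK_j$ is direct. The form of $H_j$ vanishes on each of $E^\pm$, because $H_j$ is symmetric, $J$ is skew and $\lambda_{jk}+\lambda_{jl}\neq0$. A subspace on which this form is non-positive has dimension at most $k_j+\dim\cK_j$. Hence, if $\bs v$ is $H_j$-orthogonal to $E^\pm$ and $\la H_j\bs v,\bs v\ra\le0$, then $\bs v\in E^\pm+\cK_j$.

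Taking $\bs v\in E^-$ gives the invertibility. Using both signs, we see that the form is positive on $\{a_j^+=a_j^-=0\}\setminus\cK_j$. Since it is a compact perturbation of a coercive form, the inequality follows. By continuity the constants are uniform for small $\omega_j$.
\end{proof}

\subsection{Localized energies}
We call a bounded vector field $X=(X^0,X')$ on $\R^d$ \emph{admissible at scale} $\ell\ge1$ if the balls $B(y_j,\ell)$ are disjoint and
\[
|X'|\le X^0\le2\max_j\gamma_j^2\quad\text{on }\R^d,\qquad X=\mu_j(1,\beta_j)\quad\text{on }B(y_j,\ell),
\]
for some constants $\mu_j\ge1$. With $V:=1-\sum_jf'(q_j)$, we set
\begin{align*}
\cE_X(\bs\psi)&:=\int(X^0e-X'\cdot m)\,dx-\sum_j\mu_jM_j/\gamma_j,\\
\cQ_X(\bs v)&:=\frac12\int X^0\big(v_2^2+|\nabla v_1|^2+Vv_1^2\big)+2v_2X'\cdot\nabla v_1\,dx .
\end{align*}

\begin{lem}\label{lem:coer}
If $X$ is admissible at scale $\ell$, then, with constants independent of $X$ and $\ell$,
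\begin{align}
\cQ_X(\bs v)&\ge c\int(X^0-|X'|)|\bs v|^2-C\big(|a|^2+|n|^2+\ell^{-1}\|\bs v\|^2\big),\label{eq:coer1}\\
\cQ_X(\bs v)&\ge c|\tilde n|^2-C\big(|a|^2+\ell^{-1}\|\bs v\|^2\big),\label{eq:coer2}\\
|\cE_X(\bs q+\bs v)-\cQ_X(\bs v)|&\le C\big(\|\bs v\|^{2+\theta}+e^{-c\ell}\big)\qquad\text{if }\|\bs v\|\le1.\label{eq:taylor}
\end{align}
\end{lem}

\begin{proof}
Let $\chi_j:=\chi(2(x-y_j)/\ell)$ and $\chi_0^2:=1-\sum_j\chi_j^2$. Up to $O(e^{-c\ell})$, we have $V=W''(q_j)$ on $B(y_j,\ell)$ and $V=1$ on the support of $\chi_0$. Thus
\[
2\cQ_X(\bs v)\ge\sum_j\mu_j\la H_j(\chi_j\bs v),\chi_j\bs v\ra+\int\chi_0^2(X^0-|X'|)|\bs v|^2-C\ell^{-1}\|\bs v\|^2 .
\]
Replacing $\bs v$ by $\chi_j\bs v$ changes $a^\pm_{jk}$, $n_{jl}$ and $\tilde n_{jl}$ by $O(e^{-c\ell}\|\bs v\|)$. For any $\bs w\in\cH$,
\[
\|\bs w\|\lesssim\dist(\bs w,\cK_j)+\sum_l|\la\xi_{jl},w_1\ra|,\qquad|\la\xi_{jl},w_2+\beta_j\cdot\nabla w_1\ra|\lesssim\dist(\bs w,\cK_j).
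\]
So Lemma \ref{lem:one} gives \eqref{eq:coer1} and \eqref{eq:coer2}.

For \eqref{eq:taylor}, expand $\cE_X$ around $\bs q$. Up to $O(e^{-c\ell})$, the terms of order zero and one are those of $\sum_j\mu_j\big(\int(e-\beta_j\cdot m)-M_j/\gamma_j\big)$, with the $j$-th summand expanded around $\bs q_j$. These terms vanish. In the quadratic term, $|W''(q)-V|\lesssim e^{-c\ell}$. The remainder is bounded using \eqref{eq:holder} and the Sobolev embedding.
\end{proof}

\subsection{Modulations}
\begin{lem}\label{lem:mod}
Under the assumptions of Theorem \ref{thm:exp}, with $L_0$ large, there are $C^1$ functions $y_j(t)$ and $\omega_j(t)$, defined for large $t$, such that $\bs v:=\bs\psi-\bs q$ satisfies $n=0$ and
\begin{gather}
\|\bs v\|+|\bs y-\bar{\bs y}|+|\bs\omega|\lesssim\|\bs\psi-\bs Q(\bar{\bs y})\|,\qquad
|\dot y_j-\beta_j|+|\dot\omega_j|\lesssim\|\bs v\|,\label{eq:mod}\\
|\dot a^\pm_{jk}\mp\lambda_{jk}a^\pm_{jk}|\lesssim\|\bs v\|^{1+\theta}+e^{-c_0t}.\label{eq:modes}
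\end{gather}
Here $c_0>0$ does not depend on $\psi$. In particular, $\bs v(t)\to0$ and $y_j(t)-\beta_jt=o(t)$.
\end{lem}

\begin{proof}
The Jacobian of $n$ with respect to $(\bs y,\bs\omega)$ is a small perturbation of minus the block diagonal Gram matrix of the $\xi_{jl}$. The implicit function theorem gives the parameters and the first bound. They are $C^1$ because $\psi$ is $C^1$ with values in $L^2$.

Let $\mathrm{Mod}_i:=(\dot y_i-\beta_i)\cdot\partial_{y_i}\bs q_i+\dot\omega_i\cdot\partial_{\omega_i}\bs q_i\in\cK_i$. For each $j$,
\[
\partial_t\bs v=(JH_j-\beta_j\cdot\nabla)\bs v-\sum_i\mathrm{Mod}_i+\Big(0,\ f(q+v_1)-\sum_if(q_i)-f'(q_j)v_1\Big).
\]
The first component reads $\partial_tv_1=v_2-\sum_i(\mathrm{Mod}_i)_1$. Differentiating $n=0$ thus gives the second bound in \eqref{eq:mod}. It follows that $\dot y_j\to\beta_j$, so the centres separate linearly.

Now pair the equation with $\alpha^\pm_{jk}$. The term $JH_j\bs v$ gives $\pm\lambda_{jk}a^\pm_{jk}$. The transport term cancels with the time derivative of $\alpha_{jk}^\pm$, up to $O(\|\bs v\|^2)$. The term $\mathrm{Mod}_j$ gives zero, and the terms involving another soliton are $O(e^{-c_0t})$. The nonlinear remainder is $O(\|\bs v\|^{1+\theta})$ by \eqref{eq:holder}.
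\end{proof}

We will repeatedly use the pointwise bound
\begin{equation}\label{eq:pt}
|e|+|m|+|\mathsf T|+|\bs\psi|^2\lesssim|\bs v|^2+|v_1|^{p+1}+\sum_je^{-c|x-y_j|}.
\end{equation}

\section{Exponential convergence of pure multi-solitons}\label{sec:exp}
In this section $\psi$ is as in Theorem \ref{thm:exp}, $\bs v$ is given by Lemma \ref{lem:mod}, and all times are large. Put $z_j:=x-\beta_jt$. Fix $\eta>0$ and $r_0<1$ such that the balls $B(\beta_j,2\eta)$ are disjoint and contained in $B(0,r_0)$. Define
\begin{equation}\label{eq:G}
X_*:=\Big(1,\sum_j\beta_j\chi\Big(\frac{z_j}{\eta t}\Big)\Big),\qquad\cG(t):=\cE_{X_*}(\bs\psi(t)),\qquad\mathcal I(t):=\int_{|x|\le r_0t}|\bs v|^2\,dx .
\end{equation}
The field $X_*$ is admissible at scale $\eta t/2$. Its derivatives are $O(1/t)$ and are supported in the annuli $\eta t\le|z_j|\le2\eta t$. After decreasing $c_0$, Lemma \ref{lem:coer}, \eqref{eq:cons} and \eqref{eq:pt} give
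\begin{gather}
c\|\bs v\|^2-C|a|^2-Ce^{-c_0t}\le\cG\le C\|\bs v\|^2+Ce^{-c_0t},\label{eq:G1}\\
|\cG'|\lesssim t^{-1}\big(\mathcal I+\|\bs v\|^{2+\theta}+e^{-c_0t}\big).\label{eq:G2}
\end{gather}
Fix $\sigma_0>0$ with $4\sigma_0<\min(c_0,\min\lambda_{jk})$.

\subsection{An alternative}
The following argument is of the same type as the ODE lemma of Merle-Zaag \cite{MZ}.

\begin{lem}\label{lem:alt}
Either $\|\bs v(t)\|\lesssim e^{-\sigma_0t}$, or for all large $t$
\begin{equation}\label{eq:slow}
\cG\simeq\|\bs v\|^2,\qquad|\cG'|\lesssim\cG/t,\qquad\cG\ge t^{-C},\qquad|a|^2\lesssim\cG^{1+\theta}.
\end{equation}
\end{lem}

\begin{proof}
Let $A:=|a^+|^2$, $B:=|a^-|^2+e^{-4\sigma_0t}$, $g:=|\cG|$ and $Z:=\|\bs v\|^2+e^{-4\sigma_0t}$. By \eqref{eq:modes}, \eqref{eq:G1} and \eqref{eq:G2},
\[
Z\simeq A+B+g,\qquad A'\ge4\sigma_0A-o(Z),\qquad B'\le-4\sigma_0B+o(Z),\qquad|g'|\lesssim Z/t .
\]
At large times where $U:=A-B-g$ is positive, $Z\lesssim A$ and so $U'\ge\sigma_0U$. Since $U$ is bounded, it is non-positive for large $t$. Thus $Z\simeq B+g$.

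Consequently $(g-B)'>0$ at almost every large time where $g\le2B$. So either $g\le B$ for all large $t$, or $g>B$ for all large $t$. In the first case $Z\simeq B$ and $B'\le-2\sigma_0B$, which gives the exponential decay.

In the second case $Z\simeq g$ and $|g'|\lesssim g/t$. Hence $g(s)\le\max(s/t,t/s)^Cg(t)$ for large $s$ and $t$, and $g\ge t^{-C}$ after increasing $C$. It follows that $g\simeq\|\bs v\|^2$. Integrating \eqref{eq:modes} from $\infty$ for $a^+$, and from a fixed time for $a^-$, we get $|a|\lesssim g^{(1+\theta)/2}$. Now \eqref{eq:G1} shows that $\cG>0$, so $\cG=g$.
\end{proof}

In the next two subsections we assume \eqref{eq:slow}. Then $e^{-ct^{2/3}}\le\cG^2$ for large $t$. By Lemma \ref{lem:coer}, every $X$ admissible at a scale $\ell\ge t^{2/3}/2$ satisfies
\begin{equation}\label{eq:EX}
c\int(X^0-|X'|)|\bs v|^2-C\big(\ell^{-1}+\cG^{\theta/2}\big)\cG\le\cE_X(\bs\psi)\le C\cG .
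\end{equation}

\subsection{The dilation estimate}
\begin{prop}\label{prop:dil}
There are $\kappa\in(0,1)$ and $C_1$ with the following property. Let $R(t)=\delta t$ with $0<\delta\le\eta$, or let $R(t)=t^{2/3}$, and set
\[
\varepsilon(t):=(R/t)^\kappa+R^{-1}+\cG^{\theta/2}.
\]
If $s$ is large enough, depending on $R$, and if $|y_j(\tau)-\beta_j\tau|\le R(\tau)/2$ for all $j$ and all $\tau\in[s,t]$, then
\begin{equation}\label{eq:dil}
s\,\cG(s)\le C_1\,t\,\cG(t)\exp\Big(C_1\int_s^t\varepsilon(\tau)\frac{d\tau}\tau\Big).
\end{equation}
\end{prop}

\begin{proof}
We glue the dilation current inside the light cone to the conserved currents $P_j:=P_{(1,\beta_j)}$ near the solitons. Let
\[
\zeta:=\min\big(1,(t-|x|)_+\big),\qquad\rho_j:=\min\big(1,(R/|z_j|)^\kappa\big)\chi\Big(\frac{z_j}{\eta t}\Big),\qquad\rho:=\sum_j\rho_j .
\]
The $\rho_j$ have disjoint supports, on which $\zeta=1$. Define
\[
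\cD(t):=\int\Big((\zeta-\rho)\Pi^0+t\sum_j\rho_jP_j^0\Big)dx-t\sum_jM_j/\gamma_j .
\]

\emph{Step 1: size of $\cD$.} We have
\[
\cD=t\,\cE_X(\bs\psi)+\tfrac{d-1}2\int(\zeta-\rho)\psi\psi_t,\qquad X:=(\zeta-\rho)(1,x/t)+\sum_j\rho_j(1,\beta_j).
\]
This field is admissible at scale $R/2$, and $X^0-|X'|\ge1-r_0$ for $|x|\le r_0t$. The function $\zeta-\rho$ vanishes on the balls $B(y_j,R/2)$, so the last integral is $O(\cG)$. Since $t\varepsilon\ge1$, \eqref{eq:EX} yields
\begin{equation}\label{eq:Dsize}
c\,t\,\mathcal I-Ct\varepsilon\cG\le\cD\le Ct\,\cG .
\end{equation}

\emph{Step 2: almost monotonicity.} We claim that, if $\kappa$ is small enough,
\begin{equation}\label{eq:Dmon}
\cD'\ge-C\varepsilon\cG .
\end{equation}
Since $\partial_\mu P_j^\mu=0$, we have $\cD'=D_1+D_2+D_3+D_4$, where
\begin{align*}
D_1&=\int(\zeta-\rho)\,\partial_\mu\Pi^\mu,&D_2&=\int_{t-1<|x|<t}\Big(\Pi^0-\frac x{|x|}\cdot\Pi'\Big),\\
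D_3&=\sum_j\Big(\int\rho_jP_j^0-M_j/\gamma_j\Big),&D_4&=\sum_j\int\partial_\mu\rho_j\,\big(tP_j^\mu-\Pi^\mu\big).
\end{align*}
The integrands of $D_1$, $D_2$ and $D_4$ vanish on the balls $B(y_j,R/2)$, and outside these balls
\[
\int|\psi|^{2+\theta}+|\psi|^{p+1}\lesssim\cG^{1+\theta/2}.
\]
As $\zeta-\rho\ge0$, \eqref{eq:div} gives $D_1\ge-C\cG^{1+\theta/2}$. In \eqref{eq:flux}, the sum of the first two terms is at least $-C\psi^2/t$, and $0<t-|x|<1$. Thus $D_2\ge-C(t^{-1}+\cG^{\theta/2})\cG$.

The term $D_3$ equals $\cE_{\tilde X}(\bs\psi)$ for the admissible field $\tilde X=\sum_j\rho_j(1,\beta_j)$. By \eqref{eq:EX},
\[
D_3\ge c_1\int\rho|\bs v|^2-C\varepsilon\cG,
\]
with $c_1>0$ independent of $\kappa$.

For $D_4$, observe that
\[
tP_j-\Pi=-P_{(0,z_j)}-\tfrac{d-1}2(\psi\psi_t,-\psi\nabla\psi).
\]
On the support of $\nabla_{t,x}\rho_j$ we have $1\le R\le|z_j|\le t$, so this current is bounded by $C|z_j|(|m|+|\mathsf T|+|\bs\psi|^2)$. Since $0\le R'/R\le1/t$, we also have there
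\[
|z_j|\,|\nabla_{t,x}\rho_j|\le C\kappa\rho_j+C(R/t)^\kappa .
\]
The first term comes from the power weight and the second from the cut-off $\chi$. By \eqref{eq:pt},
\[
|D_4|\le C_2\kappa\int\rho|\bs v|^2+C\varepsilon\cG,
\]
with $C_2$ independent of $\kappa\in(0,1)$. Choosing $\kappa\le c_1/C_2$ proves \eqref{eq:Dmon}.

\emph{Step 3: conclusion.} Let $\Theta:=t\cG(t)+\int_s^t\varepsilon\cG$. By \eqref{eq:Dsize} and \eqref{eq:Dmon}, for $\tau\in[s,t]$,
\[
\mathcal I(\tau)\lesssim\Theta/\tau+\varepsilon(\tau)\cG(\tau).
\]
By \eqref{eq:G2}, $|\cG'(\tau)|\lesssim\Theta\tau^{-2}+\tau^{-1}\varepsilon(\tau)\cG(\tau)$. Integrating over $[s,t]$, we find
\[
s\cG(s)\le C_1t\cG(t)+C_1\int_s^t\varepsilon\cG,
\]
with $C_1$ independent of $R$. The same holds with $s$ replaced by any point of $[s,t]$, so Gronwall's inequality gives \eqref{eq:dil}.
\end{proof}

\begin{prop}\label{prop:lower}
If \eqref{eq:slow} holds, then $\liminf_{t\to\infty}t\,\cG(t)>0$.
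\end{prop}

\begin{proof}
First take $R=\delta t$, with $\delta$ so small that $C_1\varepsilon\le1/2$ for large times. Since $y_j-\beta_jt=o(t)$, Proposition \ref{prop:dil} applies, and gives $\cG(s)\le C_1(t/s)^{3/2}\cG(t)$ for $T\le s\le t$ with some fixed $T$. By \eqref{eq:mod},
\begin{equation}\label{eq:drift}
|y_j(t)-\beta_jt|\lesssim1+\int_T^t\cG(s)^{1/2}ds\lesssim1+t\,\cG(t)^{1/2}.
\end{equation}

Suppose now that $t_n\cG(t_n)\to0$ for some $t_n\to\infty$. Fix a large $T_1$. Let $s_n\ge T_1$ be minimal such that $\tau\cG(\tau)\le1$ on $[s_n,t_n]$. On this interval, \eqref{eq:drift} gives $|y_j(\tau)-\beta_j\tau|\le\tau^{2/3}/2$. So Proposition \ref{prop:dil} applies with $R=\tau^{2/3}$, and
\[
\varepsilon(\tau)\le\tau^{-\kappa/3}+\tau^{-2/3}+\tau^{-\theta/2}.
\]
Hence $s_n\cG(s_n)\lesssim t_n\cG(t_n)\to0$. By minimality, $s_n=T_1$ for large $n$. Thus $\cG(T_1)=0$, which contradicts \eqref{eq:slow}.
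\end{proof}

\subsection{The centre of energy}
\begin{prop}\label{prop:centre}
If \eqref{eq:slow} holds, then for some $T$ and all $t\ge2T$,
\[
\int_T^t\cG(s)\,ds\lesssim1+|\bs y(t)-\bs\beta t| .
\]
\end{prop}

\begin{proof}
Let $\vartheta(s):=\min(1,(1-\kappa_1\log s)_+)$, where $\kappa_1>0$ is small. Then $\vartheta=1$ on $[0,1]$, $\vartheta=0$ for $s\ge e^{1/\kappa_1}$, and $|s\vartheta'(s)|\le\kappa_1$. For $0<\delta\le\eta e^{-1/\kappa_1}$, put
\[
\vartheta_j:=\vartheta\Big(\frac{|z_j|}{\delta t}\Big),\qquad h:=\sum_j\gamma_j^2(\beta_j\cdot z_j)\vartheta_j,\qquad X:=(1-\partial_th,\nabla h).
\]
Using $1+\gamma_j^2|\beta_j|^2=\gamma_j^2$, we find, uniformly in $\delta$,
\[
X=\Big(1-\sum_j\vartheta_j\Big)(1,0)+\sum_j\vartheta_j\gamma_j^2(1,\beta_j)+O(\kappa_1),
\]
and $X=\gamma_j^2(1,\beta_j)$ exactly for $|z_j|\le\delta t$. Since $\gamma_j^2(1-|\beta_j|)\ge1/2$, we can fix $\kappa_1$ so that $X^0-|X'|\ge1/4$ and, for large $t$, $X$ is admissible at scale $\delta t/2$ with $\mu_j=\gamma_j^2$.

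The conserved energy $\int e$ equals its limit as $t\to\infty$, which is $\sum_j\gamma_jM_j=\sum_j\mu_jM_j/\gamma_j$. Therefore \eqref{eq:cons} gives the exact identity
\[
\frac d{dt}\int he\,dx=\int(e\,\partial_th+m\cdot\nabla h)\,dx=-\cE_X(\bs\psi).
\]
By \eqref{eq:EX}, $\cE_X(\bs\psi)\ge c\,\cG$ for $t\ge T=T(\delta)$, with $c$ independent of $\delta$.

The function $h$ is Lipschitz in $x$, uniformly in $\delta$. It vanishes at the points $\beta_jt$, and $|h|\le C\delta t$. So \eqref{eq:pt} gives
\[
\Big|\int he\,dx\Big|\le C\big(1+|\bs y-\bs\beta t|\big)+C\delta t\,\cG .
\]
Consequently,
\[
\int_T^t\cG\le C_\delta+C|\bs y(t)-\bs\beta t|+C\delta t\,\cG(t),
\]
with $C$ independent of $\delta$. By \eqref{eq:slow}, $t\cG(t)\lesssim\int_{t/2}^t\cG$. For small $\delta$ the last term is thus absorbed by the left-hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Apply Lemma \ref{lem:alt}. If $\|\bs v\|\lesssim e^{-\sigma_0t}$, then by \eqref{eq:mod} the functions $\bs y-\bs\beta t$ and $\bs\omega$ converge at the rate $e^{-\sigma_0t}$. The limit of $\bs\omega$ is $0$, and $\bs y-\bar{\bs y}\to0$. This is (i).

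Otherwise, Proposition \ref{prop:lower} gives $\|\bs v\|^2\simeq\cG\gtrsim1/t$. Then Proposition \ref{prop:centre} gives $|\bs y-\bs\beta t|\gtrsim\log t$ for large $t$. By \eqref{eq:mod}, this is (ii).
\end{proof}

\section{Classification of pure multi-solitons}\label{sec:class}
We now freeze the parameters, taking $\bs y=\bs\beta t+\bs x_0$ and $\bs\omega=0$. The function $\psi=q+v$ solves \eqref{eq:nkg} if and only if
\begin{equation}\label{eq:v}
\partial_t^2v-\Delta v+Vv=\cN(v):=f(q+v)-\sum_jf(q_j)-\sum_jf'(q_j)v .
\end{equation}
Fix $\sigma\in(0,\sigma_0]$ so small that
\begin{equation}\label{eq:inter}
\Big\|f(q)-\sum_jf(q_j)\Big\|_{L^2}+\Big\|f'(q)-\sum_jf'(q_j)\Big\|_{L^\infty}\lesssim e^{-\sigma t}.
\end{equation}
Given an initial time $T$ and a space-time norm $Z$, we write
\[
\|v\|_{Z,\sigma}:=\sup_{t\ge T}e^{\sigma(t-T)}\|v\|_{Z([t,t+1])}.
\]

\begin{lem}\label{lem:lin}
Let $T$ be large, $b\in\R^K$ and $\|g\|_{\cS^*,\sigma}<\infty$. There is a unique solution $v=\mathcal R(b,g)$ of
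\begin{equation}\label{eq:lin}
\partial_t^2v-\Delta v+Vv=g,\qquad a^-(T)=b,
\end{equation}
with $\|v\|_{\cS,\sigma}<\infty$. Uniformly in $T$,
\begin{equation}\label{eq:linest}
\|v\|_{\cS,\sigma}\le C_3\big(|b|+\|g\|_{\cS^*,\sigma}\big),\qquad\|v\|_{\cS_0,\sigma}\le C_3\big(|b|+\|g\|_{\cS_0^*,\sigma}\big).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: a priori estimate.} Assume first that $\Gamma:=|b|+\|g\|_{L^1L^2,\sigma}<\infty$. Let $v$ solve \eqref{eq:lin} on $[T,T']$, with $\bs v(T')$ in the span of the $\cY^-_{jk}(T')$. Put $\mu:=\sup_{[T,T']}e^{\sigma(t-T)}\|\bs v(t)\|$ and $\cQ:=\cQ_{X_*}(\bs v)$, with $X_*$ as in \eqref{eq:G}. We have
\begin{gather*}
|\dot a^\pm_{jk}\mp\lambda_{jk}a_{jk}^\pm|\lesssim\|g\|_{L^2}+t^{-1}\|\bs v\|,\qquad\dot n=\tilde n,\qquad
|\cQ'|\lesssim\|g\|_{L^2}\|\bs v\|+t^{-1}\|\bs v\|^2 .
\end{gather*}
In the last bound no derivative of $V$ is needed. Indeed, the potentials contribute to $\cQ'$ only the terms $\int f'(q_j)v_1(X_*'-\beta_j)\cdot\nabla v_1$, which are $O(e^{-ct}\|\bs v\|^2)$.

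Write $F\prec G$ for $|F(t)|\lesssim e^{-\sigma(t-T)}G$. Integrating forward, $a^-\prec\Gamma+\mu/T$. By Lemma \ref{lem:one}, $\|\bs v(T')\|\lesssim|a^-(T')|$. Integrating backward from $T'$, we then obtain
\[
a^+\prec\Gamma+\mu/T,\qquad|\cQ|^{1/2}\prec\Gamma':=\Gamma+(\mu\Gamma)^{1/2}+\mu T^{-1/2}.
\]
By \eqref{eq:coer2}, $\tilde n\prec\Gamma'$, and another backward integration gives $n\prec\Gamma'$. Finally \eqref{eq:coer1} yields $\mu\lesssim\Gamma'$, so $\mu\lesssim\Gamma$ for large $T$. The same proof applies when $T'=\infty$ and $\mu<\infty$, without boundary terms. This gives uniqueness.

\emph{Step 2: existence.} For finite $T'$, the map sending $\bs v(T')\in\operatorname{span}\{\cY^-_{jk}(T')\}$ to $a^-(T)$ is an affine map between spaces of dimension $K$. It is injective by Step 1, hence onto. A weak limit as $T'\to\infty$ gives a solution on $[T,\infty)$ with $\mu\lesssim\Gamma$. By \eqref{eq:str}, $\|v\|_{\cS,\sigma}\lesssim\Gamma$.

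\emph{Step 3: general $g$.} Let $w$ be the Duhamel integral of $g$ from $t=\infty$ for the free equation. The free flow is unitary on $\cH$ and on $\cH_0$. Summing \eqref{eq:str} over unit intervals gives
\[
\|w\|_{\cS,\sigma}\lesssim\|g\|_{\cS^*,\sigma},\qquad\|w\|_{\cS_0,\sigma}\lesssim\|g\|_{\cS_0^*,\sigma}.
\]
The difference $v-w$ must solve \eqref{eq:lin} with source $(1-V)w$ and datum $b-(\la\alpha^-_{jk}(T),\bs w(T)\ra)_{j,k}$. For this problem, $\Gamma\lesssim|b|+\|w\|_{\cS_0,\sigma}$. We conclude by Steps 1 and 2, since the $\cS$ norm dominates the $\cS_0$ norm.
\end{proof}

\begin{lem}\label{lem:nl}
If $I\subset[t,t+1]$ and $\|v\|_{\cS(I)},\|w\|_{\cS(I)}\le1$, then
\[
\|\cN(v)\|_{\cS^*}\lesssim e^{-\sigma t}+\|v\|_\cS^{1+\theta},\qquad
\|\cN(v)-\cN(w)\|_{\cS_0^*}\lesssim\big(e^{-\sigma t}+\|v\|_\cS^\theta+\|w\|_\cS^\theta\big)\|v-w\|_{\cS_0}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:inter}, it suffices to treat $G(v):=f(q+v)-f(q)-f'(q)v$. With $u:=|v|+|w|$, \eqref{eq:holder} gives
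\[
|G(v)-G(w)|\lesssim(u^\theta+u^{p-1})|v-w| .
\]
For $d\le6$, both estimates follow from H\"older's inequality, using $L^\infty L^{2+2\theta}$ and $L^pL^{2p}$.

Let $d\ge7$. We may replace $p-1$ by $\frac4{d-2}$ in the last bound. Since $\theta\le1/d$, $H^{1/2}$ embeds into $L^{2/(1-\theta)}$. The second estimate then follows from
\[
\|u^\theta(v-w)\|_{L^2}\le\|u\|_{L^2}^\theta\|v-w\|_{L^{2/(1-\theta)}},\qquad
\|u^{\frac4{d-2}}(v-w)\|_{L^{r'}_{t,x}}\le\|u\|_{L^{r_*}_{t,x}}^{\frac4{d-2}}\|v-w\|_{L^r_{t,x}}.
\]

For the first estimate, write $f=f_1+f_2$, where $f_1$ is a compactly supported smooth truncation of $f$ and $f_2(s)=0$ for $|s|\le\sup|q|+1$. The contribution of $f_1$ to $G(v)$ is $O(|v|^{1+\theta})$, which we bound in $L^1L^2$. The contribution of $f_2$ is $F:=f_2(q+v)$. For $|s|\le\sup|q|$ we have $|f_2'(s+s')|\lesssim|s'|^k$ for every $k\ge\frac4{d-2}$. We use $k=\frac4{d-2}$ and $k=\frac2{r'}=\frac{d+3}{d+1}$. Let $\delta_h$ denote the spatial difference of step $h$, and let $u_h:=|v|+|v(\cdot+h)|$. Then
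\[
|F|\lesssim|v|^{\frac4{d-2}}|v|,\qquad|\delta_hF|\lesssim u_h^{\frac4{d-2}}|\delta_hv|+u_h^{2/r'}|h| .
\]
The characterization of Besov norms by differences and H\"older's inequality give
\[
\|F\|_{L^{r'}B^{1/2}_{r',2}}\lesssim\|v\|_{L^{r_*}_{t,x}}^{\frac4{d-2}}\|v\|_{L^rB^{1/2}_{r,2}}+\|v\|_{L^\infty L^2}^{2/r'}\lesssim\|v\|_\cS^{1+\theta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
The exponential rate follows from Theorem \ref{thm:exp} with $\bar{\bs y}=\bs\beta t+\bs x_0$.

\emph{Construction.} Consider the ball $\mathcal B_T:=\{\|v\|_{\cS,\sigma}\le2C_3\delta_0\}$ with the distance $\|v-w\|_{\cS_0,\sigma}$. It is complete, by weak lower semicontinuity of the stronger norm. Take $\delta_0$ small, then $T\ge T_0$ with $T_0$ large, and let $|b|<\delta_0$. By Lemmas \ref{lem:lin} and \ref{lem:nl}, the map $v\mapsto\mathcal R(b,\cN(v))$ sends $\mathcal B_T$ into itself and is a contraction with ratio $1/2$.

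Its fixed point $v_{T,b}$ is the only solution of \eqref{eq:v} in $\mathcal B_T$ with $a^-(T)=b$. The function $\psi_{T,b}:=q+v_{T,b}$ belongs to $\mathcal M$, and
\begin{equation}\label{eq:lip}
|b-b'|\lesssim\|\bs v_{T,b}(T)-\bs v_{T,b'}(T)\|_{\cH_0}\le\|v_{T,b}-v_{T,b'}\|_{\cS_0,\sigma}\lesssim|b-b'| .
\end{equation}

\emph{Exhaustion.} Let $\psi=q+v\in\mathcal M$, so that $\|\bs v(t)\|\lesssim e^{-\sigma t}$. By \eqref{eq:str}, Lemma \ref{lem:nl} and a continuity argument, $\|v\|_{\cS([t,t+1])}\lesssim e^{-\sigma t}$ for large $t$. Hence, for all large $T$, we have $v\in\mathcal B_T$ and $|a^-(T)|<\delta_0$. By uniqueness, $\psi=\psi_{T,b}$ with $b=a^-(T)$.

\emph{Manifold structure.} There is $\tau_0>0$ such that, if $T'\ge T+\tau_0$, then $v_{T,b}\in\mathcal B_{T'}$ and its stable component $\hat b:=a^-(T')$ satisfies $|\hat b|<\delta_0$. Thus $\psi_{T,b}=\psi_{T',\hat b}$. The transition map $b\mapsto\hat b$ is Lipschitz by \eqref{eq:lip}.

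Its inverse is Lipschitz too. Indeed, applying \eqref{eq:str} and Lemma \ref{lem:nl} on short intervals, we bound the difference of two of these solutions in $\cH_0$ at time $T$ by a constant times their difference at time $T'$. We then use \eqref{eq:lip} at both times. By invariance of domain, the transition map is open.

The charts corresponding to $T=T_0+k\tau_0$, $k\ge0$, therefore form a Lipschitz atlas, and $\mathcal M$ is an increasing union of open $K$-cells. By Brown's theorem \cite{Br}, such a union is homeomorphic to $\R^K$.
\end{proof}

\section{Uniqueness of multi-kinks}\label{sec:kink}
\begin{proof}[Proof of Theorem \ref{thm:kink}]
We use the following facts from \cite{CJ3}. Each $Q_j$ converges exponentially to its limits, and its derivatives decay exponentially. The kernel of $L_{Q_j}$ is spanned by $Q_j'$, and the rest of its spectrum is positive and bounded away from $0$. Finally, for each $\bs x_0$ there is exactly one solution for which \eqref{eq:pure} holds at some exponential rate. It is therefore enough to prove Theorem \ref{thm:exp} for \eqref{eq:kink}.

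Put $q:=w_0+\sum_j(q_j-w_{j-1})$ and $V:=W''(q)$. There are no rotations and no components $a^\pm$. Since $H^1(\R)\subset L^\infty$, the function $v_1$ is uniformly small, and we may take $\theta=1$ and $p=2$. The behaviour of $W$ and $q$ away from the solitons entered Sections \ref{sec:prelim} and \ref{sec:exp} at three places only.

First, in Lemma \ref{lem:coer}. Near $y_j$ the function $q-q_j$ is exponentially small, and away from the centres $q$ is exponentially close to a zero of $W$. Hence $V\ge c>0$ on the support of $\chi_0$ for large $\ell$, and the proof is unchanged. The same is true of \eqref{eq:mod}, and the centres remain ordered because the velocities are increasing.

Second, in \eqref{eq:pt}. This bound holds for $|e|+|m|+|\mathsf T|$. The term $|\bs\psi|^2$ was needed only to estimate expressions carrying the factor $d-1$, which now vanishes.

Third, in the bounds for $D_1$ and $D_2$. Now $\partial_\mu\Pi^\mu=2W(\psi)\ge0$, and the right-hand side of \eqref{eq:flux} is non-negative for $|x|\le t$. So $D_1,D_2\ge0$.

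Lemma \ref{lem:alt} and Propositions \ref{prop:dil}, \ref{prop:lower} and \ref{prop:centre} thus hold with the same proofs, and Theorem \ref{thm:exp} follows.
\end{proof}

\end{document}
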